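\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Morse-Smale dynamics in almost every direction of dilation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ghazouani has conjectured that, on a dilation surface that is not a translation surface, the directional flow is Morse-Smale in almost every direction. We prove this for every such surface that has a horizon saddle connection, or a singularity with nontrivial dilation ratio, or genus at most two. On an arbitrary dilation surface, we prove that almost every direction is either Morse-Smale or minimal. We also reduce the general conjecture to the existence of a single hyperbolic closed geodesic on every surface that is not a translation surface.
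\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \textit{dilation surface} is a closed connected surface $X$ with an atlas, defined outside a finite set $\Sigma$ of conical singularities, whose transition maps have the form $z\mapsto az+b$ with $a>0$ and $b\in\C$. Each direction of the plane defines a flow on $X$, whose return maps are affine interval exchanges. The surface is \textit{strict} if it is not a translation surface. A closed geodesic is \textit{hyperbolic} if its holonomy is not a translation. Three conjectures describe the expected dynamics.

\begin{conj}[\cite{DFG}]\label{conj:one}
A strict dilation surface has at least one hyperbolic closed geodesic.
\end{conj}

\begin{conj}[{\cite[Conjecture 1.3]{Ta}}]\label{conj:open}
On a strict dilation surface, the Morse-Smale directions contain an open dense subset of $\mathbb{S}^{1}$.
\end{conj}

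\begin{conj}[Ghazouani \cite{Gh}, see also {\cite[Conjecture 2.3]{HW}}]\label{conj:full}
On a strict dilation surface, almost every direction is Morse-Smale.
\end{conj}

Tahar \cite{Ta} proved Conjecture~\ref{conj:open} for surfaces with a \textit{horizon saddle connection}, that is, a saddle connection that trajectories cross a bounded number of times. He also proved that it holds on any surface where the directions of hyperbolic closed geodesics are dense \cite[Theorem 1.4]{Ta}. In particular, Conjecture~\ref{conj:full} implies Conjecture~\ref{conj:open}, surface by surface. Boulanger, Ghazouani and Tahar \cite{BGT} proved that directions of closed geodesics are always dense, but their geodesics need not be hyperbolic. Full measure statements have been obtained for tori with two singularities \cite{Gh}, for the Disco surface \cite{BFG} and for one-holed tori \cite{HW}.

Our first result holds on every surface.

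\begin{thm}\label{thm:dichotomy}
On any dilation surface, almost every direction is either Morse-Smale or minimal.
\end{thm}

Thus the wandering intervals constructed in \cite{MMY} occur only in a null set of directions. The main theorem is the following.

\begin{thm}\label{thm:main}
Let $X$ be a strict dilation surface satisfying at least one of these conditions:
\begin{itemize}
\item[(i)] $X$ has a horizon saddle connection;
\item[(ii)] some singularity of $X$ has a nontrivial dilation ratio;
\item[(iii)] the genus of $X$ is at most two.
\end{itemize}
Then almost every direction of $X$ is Morse-Smale. Hence all three conjectures hold for $X$.
\end{thm}

Case (i) strengthens the main theorem of \cite{Ta}. Case (ii) applies in every genus: as soon as there are two singularities, it covers every linear holonomy outside a proper linear subspace. It has the following consequence, which was proved in \cite{Gh} for almost every map with two break points.

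\begin{cor}\label{cor:circle}
Let $f$ be an orientation-preserving piecewise affine homeomorphism of $\R/\mathbb{Z}$ that is not a rotation. For almost every $t$, the map $x\mapsto f(x+t)$ has a rational rotation number and all its periodic orbits are hyperbolic.
\end{cor}

We do not prove Conjecture~\ref{conj:full} in full. The remaining surfaces have genus at least three, no horizon saddle connection, and trivial dilation ratio at every singularity. For these we prove that the strongest conjecture follows from the weakest.

\begin{thm}\label{thm:equi}
If a strict dilation surface $X$ violates Conjecture~\ref{conj:full}, then there is a strict dilation surface without any hyperbolic closed geodesic that has the same genus, cone angles and dilation ratios at singularities as $X$. Consequently, Conjectures~\ref{conj:one}, \ref{conj:open} and~\ref{conj:full} are equivalent.
\end{thm}

Several ideas below have precedents. Ghazouani \cite{Gh} already studies density points of the set of minimal directions through the angles of cylinders in renormalized surfaces. Isolated saddle connections and drift inequalities come from the theory of translation surfaces \cite{KMS,MW,EM}. Here they have to be made scale-free, since there is no area. The use of subharmonic functions built from periods goes back to Forni \cite{Fo}. The function $G$ of Subsection~\ref{sec:genus2} is an analogue of the complex rotation number \cite{BG}.

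The paper is organized as follows:
\begin{itemize}
\item Section~\ref{sec:gene} contains background and notation.
\item In Section~\ref{sec:wander}, we prove Theorem~\ref{thm:dichotomy}.
\item In Section~\ref{sec:isol}, we describe degenerate surfaces by means of isolated sides.
\item In Section~\ref{sec:rec}, we prove that renormalization is recurrent in minimal directions.
\item In Section~\ref{sec:nohyp}, we study surfaces without hyperbolic closed geodesics.
\item In Section~\ref{sec:MS}, we prove Theorems~\ref{thm:main} and~\ref{thm:equi} and Corollary~\ref{cor:circle}.
\end{itemize}

\section{Generalities on dilation surfaces}\label{sec:gene}

\subsection{Holonomy and trajectories}

Continuing a chart along a loop $\gamma$ multiplies its differential by a factor $e^{\rho(\gamma)}$. This defines the \textit{linear holonomy} $\rho\in H^{1}(X\setminus\Sigma,\R)$, and $X$ is strict if and only if $\rho\neq0$. A singularity $p$ has a cone angle $2\pi k_{p}$, with $k_p\geq 1$ an integer, and a \textit{dilation ratio} $e^{c_{p}}$. In a suitable conformal coordinate $\zeta$ at $p$, the charts are the branches of
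\begin{equation}\label{eq:cone}
z=\zeta^{\,k_{p}-ic_{p}/2\pi}.
\end{equation}
We have $\sum c_{p}=0$. Marked points are counted as singularities, and we assume $\Sigma\neq\emptyset$.

Each closed geodesic lies in a maximal cylinder bounded by saddle connections. This cylinder is either \textit{flat} (a strip modulo a translation) or \textit{hyperbolic} (a sector modulo a homothety). The \textit{angle} of a hyperbolic cylinder is that of the sector.

\begin{defn}
A direction is \textit{regular} if it contains no saddle connection. Call a forward or backward half-trajectory \textit{infinite} if it does not end at a singularity. A regular direction is \textit{Morse-Smale} if each infinite half-trajectory is, or converges to, a hyperbolic closed geodesic. It is \textit{minimal} if each infinite half-trajectory is dense.
\end{defn}

All but countably many directions are regular. Adding marked points therefore does not affect our statements.

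An \textit{immersion} is a map from an open subset of $\C$ to $X\setminus\Sigma$ that is locally the inverse of a chart. Two immersions of convex sets that agree near one point agree on the whole intersection. Suppose that $\varphi(z)=\lambda z+b$ with $\lambda>0$, that $\varphi$ is not the identity, and that an immersion $f$ of a convex set satisfies $f\circ\varphi=f$ near a point $z$. Then $f([z,\varphi(z)])$ is a closed geodesic, which is hyperbolic if $\lambda\neq1$.

\subsection{Triangulations}\label{sec:triang}

After adding marked points, we may assume that $X$ is triangulated by saddle connections \cite[Section 2]{BGT}. We denote by $N$ the number of triangles, so that $\sum k_{p}=N/2$. A family of saddle connections with disjoint interiors has at most $3N/2$ elements.

By a theorem of Veech (see the appendix of \cite{DFG} and \cite[Section 3]{BGT}), $X$ then has a \textit{Delaunay triangulation}: each of its triangles is inscribed in an immersed disk. We denote by $\beta(X)$ the smallest angle that appears in a Delaunay triangulation. In a chart, let $\delta(z)$ be the radius of the largest immersed disk centered at $z$. The function $\delta$ is $1$-Lipschitz. The Voronoi cell of $p$, in which $\delta$ is the distance to $p$, is a polygon. Its sides lie on the bisectors of the Delaunay edges at $p$, and its vertices are circumcenters of Delaunay triangles at $p$. These cells tile $X$.

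A triangulated surface is determined by its combinatorics and the directions of its edges. So if $X_{n}$ has $N$ triangles and $\beta(X_{n})$ is bounded below, a subsequence \textit{converges} to a surface $Y$: the combinatorics are constant and the directions converge. There are then piecewise affine homeomorphisms $Y\to X_{n}$ whose dilatations tend to $1$, and the holonomies converge. A closed geodesic of $Y$ persists in $X_{n}$ for large $n$, with converging directions. A hyperbolic cylinder persists with an angle bounded below.

The next lemma adapts Veech's argument from disks to polygons.

\begin{lem}\label{lem:extend}
Let $\alpha\in(0,\pi)$, and suppose that every hyperbolic cylinder of $X$ has angle less than $\frac14\sin\frac{\alpha}{2}$. Let $f$ be an immersion of a bounded open convex polygon whose angles are at least $\alpha$. Then $f$ extends continuously to the closure. It extends as an immersion near every boundary point that is not sent to $\Sigma$.
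\end{lem}

\begin{proof}
Put $c=\sin\frac\alpha2$. Given a boundary point $z_{0}$, choose $z_{n}\to z_{0}$ such that the disk $D(z_{n},cd_{n})$ lies in the polygon, where $d_{n}=|z_{n}-z_{0}|$. We may assume that $f(z_{n})\to x\in X$.

Suppose $x\in\Sigma$. In the scale of $f$, the distance from $f(z_{n})$ to $x$ is at least $cd_{n}$, and it is negligible compared with the size of a fixed conical neighborhood of $x$. So for large $n$, the part of the polygon inside $D(z_{n},2d_{n})$ is sent into this neighborhood, where the statement is clear.

Suppose $x\notin\Sigma$. Let $\lambda_{n}$ be the derivative of $f$ at $z_{n}$ in a fixed chart at $x$. The sequence $\lambda_{n}d_{n}$ is bounded because $\delta$ is bounded near $x$, so we may assume that it converges. If the limit is $0$, then $f$ extends as an immersion to $D(z_{n},2d_{n})$ for large $n$. Otherwise, there are points $z_{n}'=z_{n}+o(d_{n})$ with $f(z_{n}')=x$. For $m\gg n\gg1$, the contraction
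$$\varphi(z)=z_{m}'+\frac{\lambda_{n}}{\lambda_{m}}(z-z_{n}')$$
sends $D(z_{n}',cd_{n}/4)$ into $D(z_{m},cd_{m})$, and $f\circ\varphi=f$ on this disk. The closed geodesics $f([z,\varphi(z)])$ sweep out a hyperbolic cylinder of angle at least $c/4$, which is excluded.
\end{proof}

\subsection{Renormalization}\label{sec:renorm}

For $\tau$ in the upper half-plane $\HH$, let $X_{\tau}$ be the surface obtained by replacing each chart $x+iy$ by $z_{\tau}=x+\tau y$. It has the same trajectories and the same linear holonomy as $X=X_{i}$. Its Beltrami coefficient is holomorphic in $\tau$. Therefore normalized Abelian differentials of the first and third kinds on $X_\tau$, and their integrals along fixed paths, are holomorphic in $\tau$ \cite{Be}.

For a nonzero vector $v=(x,y)$, we write $|v|_{\tau}=|x+\tau y|$. The function $\log|v|_{\tau}$ is harmonic. Both this function and $\log(|v|_{\tau}/|w|_{\tau})$ are $1$-Lipschitz for the hyperbolic metric.

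We identify the direction of $\pm(-t,1)$ with $t\in\R\subset\partial\HH$. In $X_{\tau}$, this direction has argument $\arg(\tau-t)$. So the normalized angular measure of $X_{\tau}$ is the harmonic measure seen from $\tau$. Let $m(X_\tau)=m(\tau)$ be the normalized measure of the set of \textit{nonminimal} directions of $X_{\tau}$. Then $m$ is a bounded harmonic function, and every hyperbolic cylinder of $X_{\tau}$ has angle at most $\pi m(\tau)$.

Let $(\tau_{n})_{n\geq0}$ be hyperbolic Brownian motion started at $i$ and observed at integer times. Let $P$ be its transition operator. The kernel of $P$ is positive, radial, and has finite moments. We use the following standard facts.
\begin{itemize}
\item Almost surely, $\tau_{n}$ converges to a point $t\in\R$, whose law is the harmonic measure. A bounded harmonic function converges along $\tau_{n}$ to its boundary value at $t$.
\item A bounded holomorphic map $g:\HH\to\C^{d}$ that is not identically zero has almost surely a nonzero limit along $\tau_{n}$, because $\log|g(\tau_{n})|$ is a submartingale that is bounded above.
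\item Consequently, a holomorphic function with values in the upper or lower half-plane has almost surely a finite nonzero limit.
\end{itemize}

\section{Wandering intervals}\label{sec:wander}

Fix a triangulation of $X$ and a regular direction $\theta$. Let $T$ be the map that sends a point of an edge to the next point where its trajectory meets an edge. It is piecewise affine, and bijective outside finite sets.

An open subsegment of a saddle connection is \textit{free} if no forward trajectory from it meets $\Sigma$. It is \textit{attracted} if, in addition, these trajectories converge to a hyperbolic closed geodesic. Since the iterates of $T$ are affine on a free segment, such a segment is attracted as soon as one of its subsegments is.

\begin{lem}\label{lem:return}
If a trajectory leaving a free segment $J$ comes back to $J$, then $J$ is attracted.
\end{lem}

\begin{proof}
Let $e$ be the saddle connection containing $J$. The strip of trajectories leaving $J$ contains no singularity, so at this return it crosses $e$ entirely. This gives an increasing affine map $g:J\to e$ such that $g(J)$ meets $J$. Then $L=\bigcup_{n\geq0}g^{n}(J)$ is a free segment and $g(L)\subset L$. Hence $g$ is the identity or a contraction with a fixed point in $\overline{L}$. The identity would give a flat cylinder, hence a saddle connection in direction $\theta$. The fixed point gives a closed geodesic or a closed chain of saddle connections. Since $\theta$ is regular, it gives a hyperbolic closed geodesic, which attracts $L$.
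\end{proof}

\begin{prop}\label{prop:wander}
For almost every $\theta$, every free subsegment of an edge is attracted.
\end{prop}

\begin{proof}
It is enough to treat a fixed segment $J$, taken among the countably many with rational endpoints. Let $F$ be the Borel set of directions for which $J$ is free. Let $\theta\in F$ be a regular direction for which $J$ is not attracted. We show that $\theta$ is not a Lebesgue density point of $F$.

Let $I_{n}$ be the maximal free segment containing $T^{n}(J)$. By Lemma~\ref{lem:return}, the $I_{n}$ are pairwise disjoint. So there is $n_{0}$ such that, for $n\geq n_{0}$, the closure of $I_{n}$ contains no vertex and no discontinuity of $T^{\pm1}$. By maximality, $T(\overline{I_{n}})=\overline{I_{n+1}}$ for $n\geq n_{0}$. Let $y$ be the right endpoint of $I_{n_{0}}$. Its forward trajectory is infinite. By maximality again, for each small $\epsilon>0$, some trajectory from $(y,y+\epsilon)$ hits a vertex. Let $v$ be the first vertex hit. The number of triangles crossed before reaching $v$ tends to infinity as $\epsilon\to0$.

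Develop in the plane the strip leaving $J$ and, after $n_{0}$ steps, the wider strip leaving $I_{n_{0}}\cup[y,y+\epsilon)$, up to $v$. The strip of $J$ has constant width, and the triangles have finitely many shapes. So it meets each successive triangle in a region of area bounded below. Hence the distance $R$ from $J$ to $v$ tends to infinity as $\epsilon\to0$. On the other hand, the distance from $v$ to the strip of $J$ stays bounded.

For large $R$, a segment joining a point of the middle third of $J$ to $v$ stays in the strip of $J$ during the first $n_{0}$ steps. It stays in the wider strip afterwards. It is therefore a trajectory of $X$ that hits $\Sigma$. The directions of these segments fill an interval of length at least $c/R$ within distance $C/R$ of $\theta$, where $c,C>0$ do not depend on $\epsilon$. This interval is disjoint from $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
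Let $\theta$ be a regular direction such that Proposition~\ref{prop:wander} holds for $\theta$ and for its opposite. All closed geodesics in this direction are hyperbolic. Let $\mathcal{B}$ be the union of their basins of attraction and of repulsion, which is open.

Suppose that $\theta$ is not Morse-Smale. Up to reversing time, some infinite forward half-trajectory is not closed and does not converge to a closed geodesic. Let $\Omega\subset X\setminus\Sigma$ be its limit set. It is a nonempty closed union of trajectories. It contains no attracting closed geodesic, by assumption. It contains no repelling one either, since a trajectory that leaves a small annulus around such a geodesic never returns. Hence $\Omega\cap\mathcal{B}=\emptyset$.

Assume that $\Omega\neq X\setminus\Sigma$. Then some open edge meets both $\Omega$ and its complement. So there is a point $y\in\Omega$ on this edge that is an endpoint of a \textit{gap}, meaning a component of the edge minus $\Omega$. Say that the gap is on the right of $y$. One half-trajectory of $y$ is infinite. We treat the forward case, the other being symmetric.

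The points $T^{n}(y)$ are distinct, and each has a gap $G_{n}$ on its right. These gaps are disjoint, so for large $n$ they contain no discontinuity and $T(G_{n})\subset G_{n+1}$. Thus $G_{n}$ is free for large $n$, hence attracted. Its endpoint $T^{n}(y)$ is then attracted too, which contradicts $\Omega\cap\mathcal{B}=\emptyset$.

So $\Omega=X\setminus\Sigma$, and there is no closed geodesic in direction $\theta$. The argument then applies to every infinite half-trajectory, and $\theta$ is minimal.
\end{proof}

\section{Isolated saddle connections}\label{sec:isol}

\begin{defn}
A \textit{side} $e$ is a saddle connection together with the choice of a positive side. Fix a chart along $e$. Let $\mathcal{A}(e)$ be the set of vectors of the segments that start at an interior point of $e$, leave it on the positive side, and end at a singularity. We put
$$S(e)=\inf_{v\in\mathcal{A}(e)}|v|,\qquad j(e)=\frac{S(e)}{|e|}.$$
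The side is \textit{$K$-spread} if $\mathcal{A}(e)$ contains two vectors of length at most $KS(e)$ that span lines making an angle at least $1/K$.
\end{defn}

The \textit{isolation} $j(e)$ does not depend on the chart. In this section and the next, surfaces are assumed to have a minimal direction. Then $\mathcal{A}(e)\neq\emptyset$ by Lemma~\ref{lem:return}, so $j(e)$ is finite.

\begin{lem}\label{lem:count}
At most $3N$ sides satisfy $j(e)>1$.
\end{lem}

\begin{proof}
If $e$ and $e'$ cross, then $S(e)<|e'|$ and $S(e')<|e|$ in a chart at the crossing point. So $j(e)j(e')<1$. The saddle connections underlying the sides with $j>1$ therefore have disjoint interiors.
\end{proof}

The following lemma is the main geometric step. It uses the staircase of maximal rectangles that is familiar from translation surfaces (see for instance \cite{Gu}).

\begin{lem}\label{lem:door}
Given $N$ and $\alpha\in(0,\pi/2]$, there are $\alpha_{0},c,C>0$ with the following property. Suppose that every hyperbolic cylinder of $X$ has angle less than $\alpha_{0}$. Let $e$ be a side, and let $U$ be an open interval of length $\alpha$ of directions pointing to its positive side. Let $r\geq|e|$ and $A\geq C$. Suppose that every vector of $\mathcal{A}(e)$ with direction in $U$ is longer than $Ar$. Then there is a side $e'$ with $j(e')\geq A^{c}$ that satisfies one of these conditions:
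\begin{itemize}
\item[(a)] $e'$ is $C$-spread;
\item[(b)] every trajectory leaving $e$ with direction in the middle third $U_{0}$ of $U$ crosses $e'$ towards its positive side before meeting $\Sigma$, and $S(e')\geq A^{c}r$ in the chart continued along these trajectories.
\end{itemize}
In case (b), $e'$ may be $e$ itself, crossed at time zero.
\end{lem}

\begin{proof}
The constants $c,C$ depend only on $N$ and $\alpha$ and may change from line to line. We take $\alpha_{0}$ small enough for Lemma~\ref{lem:extend} to apply to polygons with angles at least $\alpha/6$. Develop $e$ onto a segment $(a,b)$ with midpoint $0$.

\textit{Step 1: a trapezoid.} Let $U_{1}$ be the closed middle two thirds of $U$. Consider the open trapezoids with base $(a,b)$ whose lateral sides diverge in the extreme directions of $U_{1}$. Those of small height are immersed. By Lemma~\ref{lem:extend}, the height can be increased until a singularity other than $a,b$ appears in the closure. Such a singularity gives a vector of $\mathcal{A}(e)$ with direction in $U$. Hence the trapezoid $\mathcal{R}$ of height $cAr$ is immersed.

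\textit{Step 2: a staircase.} Choose linear coordinates, with axes spanned by unit vectors, in which the cone over $U_{0}$ is the open positive quadrant. Then $e$ has negative slope. We write $z\leq z'$ for the coordinatewise order, and $\mathcal{Q}(z,z')$ for the open rectangle with lower corner $z$ and upper corner $z'$. Let $w=(\ell,\ell)$ with $\ell=cAr$, so small that the box $\mathcal{Q}(-w,w)$ stays well below the top line of $\mathcal{R}$.

Consider the rectangles $\mathcal{Q}(z,w)$, with $z$ in the box, to which the immersion of $\mathcal{R}$ can be continued from a neighborhood of $w$. These immersions agree with one another and with that of $\mathcal{R}$. They define an immersion $f$ on the union $\mathcal{O}$ of the rectangles. Let $\mathcal{P}$ be the set of boundary points of these rectangles that are sent to $\Sigma$ by the continuous extensions. Then $a,b\in\mathcal{P}$ and $\mathcal{P}\cap\mathcal{R}=\emptyset$. We need two observations.
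\begin{itemize}
\item[(1)] If $z$ is in the box and no $v\in\mathcal{P}$ satisfies $z\leq v$, then $z\in\mathcal{O}$. Indeed, move the lower corner of a rectangle from $w$ to $z$. By Lemma~\ref{lem:extend}, nothing obstructs the continuation up to and beyond $z$.
\item[(2)] If $v\in\mathcal{P}$ and $z\leq v$, then $|z|\geq c|v|$. Otherwise the direction of $v=(v-z)+z$ lies in $U_{1}$, and so $v\in\mathcal{R}$.
\end{itemize}
Put $r_{i}=rA^{i/(N+2)}$ and $r'=r_{N/2+1}=r\sqrt{A}$. For large $A$, we have $r'\ll\ell$.

\textit{Step 3: at most $N/2$ points of $\mathcal{P}$ satisfy $|v|\leq r'$.} Then for some $0\leq i\leq N/2$, no point of $\mathcal{P}$ satisfies $r_{i}<|v|\leq r_{i+1}$. Let $\mathcal{P}_{0}=\{v\in\mathcal{P}:|v|\leq r_{i}\}$. Let $\mathcal{K}$ be the convex set of points that are $\leq$ some point of the convex hull of $\mathcal{P}_{0}$. Its boundary consists of two half-lines parallel to the axes and of segments of negative slope that join consecutive points of $\mathcal{P}_{0}$.

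If $e\subset\partial\mathcal{K}$, then $e$ is one of these segments and we take $e'=e$. Otherwise, $(a,b)$ lies in the interior of $\mathcal{K}$. A ray from $z\in(a,b)$ with direction in $U_{0}$ leaves $\mathcal{K}$ at a point $y$ that is larger than $z$ in both coordinates. No point of $\mathcal{P}_{0}$ is larger than $z$ in both coordinates, since it would belong to $\mathcal{R}$. So $y$ is not in $\mathcal{P}_{0}$, and it is not on the two half-lines. By continuity, all these rays leave $\mathcal{K}$ through the interior of the same segment $e'$. They stay in $\mathcal{R}$ until then.

By (1) and (2), every point $z\notin\mathcal{P}_{0}$ with $|z|<cr_{i+1}$ that lies on or above the line of $e'$ belongs to $\mathcal{O}$. So $e'$ is a saddle connection. With the upper side as positive side, it satisfies $|e'|\leq2r_{i}$ and $S(e')\geq cr_{i+1}-r_{i}$. This gives (b).

\textit{Step 4: more than $N/2$ points of $\mathcal{P}$ satisfy $|v|\leq r'$.} For each such $v$, the rectangle $\mathcal{Q}(v,w)$ is immersed and determines an outgoing separatrix in direction $(1,1)$. There are only $N/2$ such separatrices, so two points $v\neq v'$ determine the same one. Then $f\circ\varphi=f$ near $v$ for a map $\varphi(z)=v'+\lambda(z-v)$. Up to exchanging $v$ and $v'$, we have $\lambda\leq1$. Hence $\varphi$ sends $\mathcal{Q}(v,w/2)$ into $\mathcal{Q}(v',w)$, and $f\circ\varphi=f$ on $\mathcal{Q}(v,w/2)$. For $z$ in $W=\mathcal{Q}(w/4,w/2)$, the segments $[z,\varphi(z)]$ lie in $\mathcal{Q}(v',w)$. They are closed geodesics of a single cylinder.

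If $\lambda=1$, this cylinder develops onto a strip containing $W$. If $\lambda<1$, it develops onto a sector containing $W$, whose apex is the fixed point $o=v+(v'-v)/(1-\lambda)$ of $\varphi$. The angle of this sector is at least $c\min(1,\ell/|o|)$ and is less than $\alpha_{0}$. For $\alpha_{0}$ small, this forces $|o|\gg\ell$. Then $\varphi$ moves each point within distance $3|o|$ of $o$ by at most $Cr'$.

In both cases, the cylinder has width $H\geq c\ell$ at the level of $W$. Each of its two boundary lines carries a $\varphi$-invariant set of singularities, with spacing at most $Cr'$ around this level. Let $e'$ be a boundary saddle connection at this level, with its positive side facing the cylinder. Then $|e'|\leq Cr'$ and $S(e')\geq cH$, so $j(e')\geq c\sqrt{A}$. The singularities of the opposite boundary show that $e'$ is $C$-spread. This gives (a).
\end{proof}

Let $J(X)$ be the maximum of $1$ and of the isolations of all sides.

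\begin{cor}\label{cor:proper}
There are $m_{0},C>0$, depending only on $N$, such that $m(X)<m_{0}$ implies $\beta(X)^{-1}\leq CJ(X)^{C}$.
\end{cor}

\begin{proof}
We may assume that $\beta=\beta(X)<\pi/12$. Let $e$ be the side opposite an angle $\beta$ in a Delaunay triangle, facing this triangle. The circumdisk has radius $R=|e|/(2\sin\beta)$, and its center is on the positive side of $e$. A segment of length less than $R$ that leaves $e$ within $\pi/4$ of the normal stays in this disk. Apply Lemma~\ref{lem:door} with $\alpha=\pi/2$, $r=|e|$ and $A=1/(4\sin\beta)$.
\end{proof}

\begin{prop}\label{prop:spread}
Let $X_{n}$ be surfaces with $N$ triangles such that $m(X_{n})\to0$ and $J(X_{n})\to\infty$. Then there is $K$ such that, along a subsequence, $X_{n}$ has a $K$-spread side whose isolation tends to infinity.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:count}, after passing to a subsequence, we can label the sides with $j>1$ by a fixed finite set. We can also assume that the isolation of each is either bounded or tends to infinity. Call \textit{deep} the sides of the second kind. For each deep side $e$, choose a vector of $\mathcal{A}(e)$ of length at most $2S(e)$. We may assume that the directions of these vectors and of the deep sides converge. Choose an interval $U$ whose closure avoids all the limit directions and their opposites. Replacing $U$ by its opposite if needed, we may assume that $U$ points to the positive side of some deep side.

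Suppose that the statement fails. Then for each deep side $e$, the vectors of $\mathcal{A}(e)$ with direction in $U$ are longer than $A_{n}S(e)$, where $A_{n}\to\infty$. Fix a large $n$. To each deep side $e$ for which $U$ points to the positive side, apply Lemma~\ref{lem:door} with $r=S(e)$. The resulting side $e'$ is deep, and (a) is excluded by our assumption. So (b) holds, and $U$ points to the positive side of $e'$. Since $S(e')>S(e)$, the trajectories need a positive time to go from $e$ to $e'$.

We can iterate, and some deep side is repeated. For each regular direction in $U_{0}$, this side is free and its trajectories come back to it. By Lemma~\ref{lem:return}, no direction of $U_{0}$ is minimal. This contradicts $m(X_{n})\to0$.
\end{proof}

\section{Recurrence}\label{sec:rec}

We now fix $X$ and work with functions on $\HH$. We write $\beta(\tau)=\beta(X_{\tau})$.

\begin{lem}\label{lem:diss}
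Let $\mathcal{A}$ be a set of nonzero vectors such that $h(\tau)=\inf_{v\in\mathcal{A}}\log|v|_{\tau}$ is finite. Then $Ph\leq h$. Suppose moreover that, measured in the coordinate $z_\tau$, two vectors of $\mathcal{A}$ have length at most $Ke^{h(\tau)}$ and span lines making an angle at least $1/K$. Then $Ph(\tau)\leq h(\tau)-c$, where $c>0$ depends only on $K$.
\end{lem}

\begin{proof}
Each function $\log|v|$ is harmonic and Lipschitz, hence $P$-invariant. This gives $Ph\leq h$. Let $v_{0}\in\mathcal{A}$ nearly achieve the infimum at $\tau$. One of the two given vectors, say $v_{1}$, makes an angle at least $1/2K$ with the line of $v_{0}$. We have
$$h\leq\log|v_{0}|-\log^{+}\frac{|v_{0}|}{|v_{1}|}.$$
The ratio $|v_{0}|/|v_{1}|$ exceeds $2$ on a hyperbolic ball of radius $1$ whose distance to $\tau$ is bounded in terms of $K$. Applying $P$ gives the result.
\end{proof}

For a side $e$, let $x_{e}(\tau)$ be the logarithm of its isolation in $X_{\tau}$. The set $\mathcal{A}(e)$ does not depend on $\tau$. So $x_{e}$ is $1$-Lipschitz, and Lemma~\ref{lem:diss} gives $Px_{e}\leq x_{e}$. Define
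$$V(\tau)=\sum_{e}\max\big(x_{e}(\tau),0\big)^{2}.$$
By Lemma~\ref{lem:count}, this sum has at most $3N$ nonzero terms.

\begin{prop}\label{prop:drift}
There is $C_{0}\geq1$ such that $PV\leq V+C_{0}$ on $\HH$. Moreover, there is $\epsilon>0$ such that $PV(\tau)\leq V(\tau)-C_{0}$ whenever $\beta(\tau)<\epsilon$ and $m(\tau)<\epsilon$.
\end{prop}

\begin{proof}
Let $d$ be the distance from $\tau$ to $\tau'$. A side with $x_{e}(\tau)\leq0$ contributes at most $d^{2}$ to $V(\tau')$. Expanding the squares of the other terms, we get
$$V(\tau')\leq V(\tau)+2\sum_{x_{e}(\tau)>0}x_{e}(\tau)\big(x_{e}(\tau')-x_{e}(\tau)\big)+6Nd^{2}.$$
Averaging over $\tau'$ gives
$$PV\leq V+C_{0}-2\sum_{x_{e}>0}x_{e}\,(x_{e}-Px_{e}).$$
All terms of the last sum are nonnegative, which proves the first claim.

Suppose that the second claim fails along a sequence of points where $\beta\to0$ and $m\to0$. By Corollary~\ref{cor:proper}, $J\to\infty$. By Proposition~\ref{prop:spread} and Lemma~\ref{lem:diss}, along a subsequence there is a side for which $x_{e}\to\infty$ while $x_{e}-Px_{e}$ is bounded below by a positive constant. Then $PV-V\to-\infty$, a contradiction.
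\end{proof}

\begin{cor}\label{cor:rec}
Almost surely, there are infinitely many $n$ with $\beta(\tau_{n})\geq\epsilon$ or $m(\tau_{n})\geq\epsilon$. If $m\equiv0$, then moreover
\begin{equation}\label{eq:freq}
\sum_{k<n}\mathbb{P}\big(\beta(\tau_{k})\geq\epsilon\big)\geq\frac n2-O(1),\qquad \E\log\frac{4}{\beta(\tau_{n})}=O(\sqrt n).
\end{equation}
\end{cor}

\begin{proof}
The function $V$ is nonnegative. As long as $\beta(\tau_{n})<\epsilon$ and $m(\tau_{n})<\epsilon$, it decreases on average by $C_{0}$ at each step. So from any starting time, the time needed to leave this region is almost surely finite.

If $m\equiv0$, we have
$$0\leq\E V(\tau_{n})\leq V(i)+C_{0}\sum_{k<n}\Big(2\,\mathbb{P}\big(\beta(\tau_{k})\geq\epsilon\big)-1\Big).$$
This gives the first estimate, and also $\E V(\tau_{n})=O(n)$. The second estimate follows, since $\log(4/\beta)\leq C(1+\sqrt V)$ by Corollary~\ref{cor:proper}.
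\end{proof}

The next lemma prevents the holonomy from disappearing in the limit. If all the $c_{p}$ vanish, then $\rho\in H^{1}(X,\R)$. We denote by $\|\rho\|_{\tau}$ the $L^2$ norm of its harmonic representative on $X_{\tau}$.

\begin{lem}\label{lem:hodge}
If all the $c_{p}$ vanish and $\rho\neq0$, then almost surely $\inf_{n}\|\rho\|_{\tau_{n}}>0$.
\end{lem}

\begin{proof}
Fix a symplectic basis of homology. Let $\mathbf a,\mathbf b$ be the real vectors of $a$-periods and $b$-periods of $\rho$, and let $Z(\tau)$ be the period matrix. The bilinear relations give
$$\|\rho\|_{\tau}=\big|(\im Z)^{-1/2}(\mathbf b-Z\mathbf a)\big|.$$
For every complex vector $u$, we have
$$|(Z+i)u|\,|u|\geq|(\im Z)^{1/2}u|^{2}+|u|^{2}.$$
Hence $(Z+i)^{-1}$ and $(\im Z)^{1/2}(Z+i)^{-1}$ have norm at most $1$. So does the transpose $(Z+i)^{-1}(\im Z)^{1/2}$. It follows that $g=(Z+i)^{-1}(\mathbf b-Z\mathbf a)$ is a bounded holomorphic map with $0<|g(\tau)|\leq\|\rho\|_{\tau}$. Almost surely, it has a nonzero limit along $\tau_{n}$.
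\end{proof}

\section{Surfaces without hyperbolic closed geodesics}\label{sec:nohyp}

In this section, $Y$ is a triangulated dilation surface without any hyperbolic closed geodesic. It has no Morse-Smale direction. By Theorem~\ref{thm:dichotomy}, we have $m\equiv0$, so Corollary~\ref{cor:rec} applies to $Y$.

\subsection{Dilation ratios at singularities}

\begin{prop}\label{prop:residue}
Every singularity of $Y$ has a trivial dilation ratio.
\end{prop}

\begin{proof}
We construct a harmonic function on $\HH$ whose averages would otherwise tend to $-\infty$. In this proof, constants may depend on $Y$ but not on $\tau$.

At each $p\in\Sigma$, fix a ray and a vector $q_{p}$ along it. Call \textit{window} the sector that starts at this ray and makes one full turn around $p$. We use on it a chart centered at $p$. As in \eqref{eq:cone}, define a conformal coordinate $\zeta$ of $Y_{\tau}$ at $p$ by
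$$\log\zeta=\frac{\log\big(z_{\tau}/z_{\tau}(q_{p})\big)}{k_{p}-ic_{p}/2\pi},$$
where the logarithm on the right is real on the chosen ray. At a fixed point of the surface, $\zeta$ is holomorphic in $\tau$. In the window, uniformly in $\tau$,
\begin{equation}\label{eq:zeta}
\log|\zeta|=\nu_{p}\log\frac{|z_{\tau}|}{|q_{p}|_{\tau}}+O(1),\qquad\text{where }\ \nu_{p}=\frac{k_{p}}{k_{p}^{2}+c_{p}^{2}/4\pi^{2}}>0.
\end{equation}

\textit{Step 1: a harmonic lower bound for the energy.} Cut $Y$ into a polygon along loops $a_{l},b_{l}$ that avoid $\Sigma$ and form a symplectic basis. Let $\omega_{\tau}$ be the differential of the third kind on $Y_{\tau}$ with residue $c_{p}/2\pi i$ at each $p$ and with $a_{l}$-periods $\rho(a_{l})$. Let $W$ be its primitive vanishing at a fixed base point. Near $p$,
$$W=\frac{c_{p}}{2\pi i}\log\zeta+w_{p}(\tau)+O(\zeta),$$
where $w_{p}$ is holomorphic in $\tau$. The function
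$$B(\tau)=\im\Big(\sum_{l}\rho(a_{l})\int_{b_{l}}\omega_{\tau}+\sum_{p}c_{p}w_{p}(\tau)\Big)$$
is therefore harmonic.

Let $Y^{\eta}$ be the complement of the disks $\{|\zeta|<\eta\}$, and put $s=\sum c_{p}^{2}/2\pi$. Let $\phi$ be a real closed $1$-form on $Y\setminus\Sigma$, of size $O(1/|\zeta|)$ near $\Sigma$, with $a_{l}$-periods $\rho(a_{l})$ and with period $c_{p}$ around each $p$. The function $\im W$ is single-valued on the polygon, and $\im\omega_{\tau}$ has zero $a_{l}$-periods. So Stokes' formula gives
$$\int_{Y^{\eta}}\phi\wedge\im\omega_{\tau}=B(\tau)+s\log\frac1\eta+o(1)\qquad(\eta\to0).$$
This applies in particular to $\phi=\re\omega_{\tau}$, for which the left-hand side is $\int_{Y^{\eta}}|\im\omega_{\tau}|^{2}$. The inequality $2\,\phi\wedge\im\omega_{\tau}\leq|\phi|^{2}+|\im\omega_{\tau}|^{2}$ then gives, for every such $\phi$,
\begin{equation}\label{eq:energy}
\int_{Y^{\eta}}|\phi|^{2}\geq B(\tau)+s\log\frac1\eta+o(1).
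\end{equation}

\textit{Step 2: a test form.} Put $D=\log(4/\beta(\tau))\geq1$. Let $r_{p}(\tau)$ be the infimum of the lengths in $Y_{\tau}$ of the saddle connections that leave $p$ in the window. Put $y_{p}=\log(r_{p}/|q_{p}|_{\tau})$.

The edges, heights and circumradii of the Delaunay triangles around $p$ are all within a factor $e^{CD}$ of one another. A saddle connection leaving $p$ is at least as long as one of these heights. So all these lengths are within a factor $e^{CD}$ of $r_{p}$. By \eqref{eq:zeta}, we can therefore choose a disk $\Delta_{p}=\{|\zeta|\leq\eta_{p}\}$ inside the Voronoi cell of $p$ such that:
\begin{itemize}
\item $\log\eta_{p}\leq\nu_{p}y_{p}$;
\item the rest of the cell lies in $\{e^{-CD}r_{p}\leq|z_{\tau}|\leq e^{CD}r_{p}\}$.
\end{itemize}

Let $\delta$ be the function of Subsection~\ref{sec:triang} for $Y_{\tau}$. The form $d\log\delta$ does not depend on the chart, and it represents $\rho$. Define $\phi=d\log\delta$ outside the disks $\Delta_{p}$, and
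$$\phi=d\log\delta-k_{p}\,d\log|\zeta|=\frac{c_{p}}{2\pi}\,d\arg\zeta\qquad\text{in }\Delta_{p}.$$
This form differs from $d\log\delta$ by the differential of a locally Lipschitz function on $Y\setminus\Sigma$. So \eqref{eq:energy} applies to it.

Outside the disks, $|\phi|\leq1/\delta$. Integrating in polar coordinates in each Voronoi cell shows that the energy of $\phi$ there is at most $CD$. Its energy in $\Delta_{p}\cap Y^{\eta}$ is $\frac{c_{p}^{2}}{2\pi}\log(\eta_{p}/\eta)$. We obtain
\begin{equation}\label{eq:B}
B(\tau)\leq C\log\frac{4}{\beta(\tau)}+\sum_{p}\frac{c_{p}^{2}\nu_{p}}{2\pi}\,y_{p}(\tau).
\end{equation}

\textit{Step 3: averaging.} The set of saddle connections in the window does not depend on $\tau$. So $Py_{p}\leq y_{p}$ by Lemma~\ref{lem:diss}. The window contains two consecutive Delaunay edges. When $\beta(\tau)\geq\epsilon$, they satisfy the second hypothesis of that lemma with a uniform constant. By \eqref{eq:freq}, there is $c>0$ such that $\E y_{p}(\tau_{n})\leq-cn+O(1)$.

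The right-hand side of \eqref{eq:B} grows at most linearly with the distance to $i$. Since the law of $\tau_{n}$ is radial, the mean value property gives $\E B(\tau_{n})=B(i)$. Combining \eqref{eq:B} and \eqref{eq:freq}, we get
$$B(i)\leq O(\sqrt n)-cn\sum_{p}\frac{c_{p}^{2}\nu_{p}}{2\pi}$$
for all $n\geq 1$. Hence every $c_{p}$ vanishes.
\end{proof}

\subsection{Genus at most two}\label{sec:genus2}

We use here the theorem of Boulanger, Ghazouani and Tahar \cite[Theorem 1.1]{BGT}: on every closed dilation surface, the directions of closed geodesics are dense.

\begin{prop}\label{prop:genus2}
If $Y$ has genus at most two, then it is a translation surface.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:residue}, $\rho\in H^{1}(Y,\R)$. Suppose that $\rho\neq0$, and let $\rho^{\ast}\in H_{1}(Y,\R)$ be its Poincar\'e dual. All closed geodesics are flat, so their classes lie in $\ker\rho$.

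We orient nonhorizontal closed geodesics upwards. Two of them, with directions $t\neq t'$, always cross with the sign of $t'-t$. So they are disjoint if and only if their intersection number $\langle\cdot,\cdot\rangle$ vanishes. They are not homotopic in $Y\setminus\Sigma$, since their holonomies are translations in different directions. Hence a family of disjoint closed geodesics with distinct directions has bounded cardinality.

By \cite{BGT}, there are thus closed geodesics $\gamma_{1},\gamma_{2}$ with directions $t_{1},t_{2}\in\R$ such that $\langle\gamma_{1},\gamma_{2}\rangle\neq0$. This is impossible in genus one, where $\ker\rho$ is a line. So the genus is two, and $(\gamma_{1},\gamma_{2},\rho^{\ast})$ is a basis of $\ker\rho$. Put $\kappa=1/\langle\gamma_{1},\gamma_{2}\rangle$. For closed square-integrable forms $\omega,\omega'$ with zero period on $\rho^{\ast}$, the bilinear relation reads
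\begin{equation}\label{eq:bil}
\int_{Y}\omega\wedge\omega'=\kappa\big(\omega(\gamma_{1})\,\omega'(\gamma_{2})-\omega(\gamma_{2})\,\omega'(\gamma_{1})\big).
\end{equation}

Up to a scalar, $Y_{\tau}$ has a unique nonzero holomorphic form $\omega_{\tau}$ with zero period on $\rho^{\ast}$. Applying \eqref{eq:bil} to $\omega_\tau$ and its conjugate shows that we can normalize $\omega_{\tau}(\gamma_{2})=1$. The holomorphic function $G(\tau)=\omega_{\tau}(\gamma_{1})$ then satisfies
$$\|\omega_{\tau}\|^{2}=\frac i2\int_Y\omega_\tau\wedge\overline{\omega_\tau}=-\kappa\im G(\tau).$$
So $G$ takes its values in the upper or the lower half-plane.

\textit{Step 1: $G$ is a real M\"obius map.} Almost surely, the following hold: $\tau_{n}$ tends to a point $t$ that is not the direction of a closed geodesic; $G(\tau_{n})$ has a limit $G_{\infty}\in\C\setminus\{0\}$; and, by Corollary~\ref{cor:rec}, a subsequence of $Y_{\tau_{n}}$ converges.

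By \cite{BGT}, the limit surface has a nonhorizontal closed geodesic. Along the subsequence, it persists as a closed geodesic $\sigma_{n}$ of $Y_{\tau_{n}}$, and $|\omega_{\tau_{n}}(\sigma_{n})|\leq C\|\omega_{\tau_{n}}\|$. In $Y_{\tau_{n}}$, the argument $\theta_{n}$ of $\sigma_n$ stays away from the horizontal. So its direction in $Y$, which is $\re\tau_{n}-\im\tau_{n}\cot\theta_{n}$, tends to $t$. We may assume that these directions are distinct.

Let $u_{n}=\langle\sigma_{n},\gamma_{1}\rangle$ and $v_{n}=\langle\sigma_{n},\gamma_{2}\rangle$. Then $\sigma_{n}=\kappa(v_{n}\gamma_{1}-u_{n}\gamma_{2})$ modulo $\rho^{\ast}$. Geodesics with the same pair of integers $(u_{n},v_{n})$ have zero intersection number, so they are disjoint. Each pair therefore occurs finitely many times, and $|u_{n}|+|v_{n}|\to\infty$. On the other hand,
$$|\kappa|\,|v_{n}G(\tau_{n})-u_{n}|=|\omega_{\tau_{n}}(\sigma_{n})|\leq C|\im G(\tau_{n})|^{1/2},$$
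and the right-hand side is bounded. Hence $u_{n}/v_{n}\to G_{\infty}$. So $G_{\infty}$ is real and has the sign of $(t-t_{1})(t-t_{2})$.

The bounded harmonic function $\arg G$ thus has boundary values $0$ almost everywhere outside the interval between $t_1$ and $t_2$. Inside this interval, they equal $\pi$ or $-\pi$, according to the half-plane containing the values of $G$. It follows that $G$ is a positive multiple of $\frac{\tau-t_{1}}{\tau-t_{2}}$ or of its reciprocal.

\textit{Step 2: conclusion.} Multiply $\omega_{\tau}$ by the denominator of $G$. Its periods on $\gamma_{1}$ and $\gamma_{2}$ become affine functions of $\tau$ with real coefficients. By \eqref{eq:bil}, there is a real constant $\kappa'$ such that
$$\int_{Y}\omega_{\tau}\wedge\omega_{\tau'}=\kappa'(\tau'-\tau),\qquad\int_{Y}\omega_{\tau}\wedge\overline{\omega_{\tau'}}=\kappa'(\overline{\tau'}-\tau).$$
In a chart, write $\omega_{\tau}=f_{\tau}\,(dx+\tau\,dy)$. Expressions such as $f_{\tau}f_{\tau'}\,dx\,dy$ do not depend on the chart. For $\tau\neq\tau'$, the identities above become
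$$\int_{Y}f_{\tau}f_{\tau'}\,dx\,dy=\int_{Y}f_{\tau}\overline{f_{\tau'}}\,dx\,dy=\int_{Y}|f_{\tau}|^{2}\,dx\,dy=\kappa'.$$
Expanding the squares shows that $f_{\tau}-f_{\tau'}$ and $f_{\tau}-\overline{f_{\tau'}}$ have zero $L^{2}$ norm. So $f_{i}$ is real. Being holomorphic, it is locally constant. The nonzero form $\omega_{i}$ is then a constant multiple of $dz$ in every chart, which forces $\rho=0$. This is a contradiction.
\end{proof}

\section{Morse-Smale dynamics}\label{sec:MS}

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
Suppose that a strict surface $X$ violates Conjecture~\ref{conj:full}. By Theorem~\ref{thm:dichotomy}, its minimal directions have positive measure. So $m(\tau_{n})\to0$ with positive probability. By Corollary~\ref{cor:rec}, almost surely on this event, a subsequence of $X_{\tau_{n}}$ converges to a surface $Y$. This surface has the same genus, cone angles and dilation ratios at singularities as $X$.

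A hyperbolic cylinder of $Y$ would persist in $X_{\tau_{n}}$ with an angle bounded below. This would contradict $m(\tau_{n})\to0$. So $Y$ has no hyperbolic closed geodesic.

If some $c_{p}$ is nonzero, then $Y$ is strict. Otherwise, suppose that $Y$ is a translation surface. The pullbacks of $\rho$ by the homeomorphisms $Y\to X_{\tau_{n}}$ then tend to $0$ in $H^{1}(Y,\R)$, and the dilatations of these homeomorphisms tend to $1$. So $\|\rho\|_{\tau_{n}}\to0$ along the subsequence. By Lemma~\ref{lem:hodge}, this happens with probability zero. Hence $Y$ can be chosen strict.

This shows that Conjecture~\ref{conj:one} implies Conjecture~\ref{conj:full}. Conjecture~\ref{conj:full} implies that the directions of hyperbolic closed geodesics are dense, hence Conjecture~\ref{conj:open} by \cite[Theorem 1.4]{Ta}. Finally, Conjecture~\ref{conj:open} clearly implies Conjecture~\ref{conj:one}.
\end{proof}

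\begin{proof}[Proof of Theorem~\ref{thm:main}]
A dense trajectory in a regular direction crosses every saddle connection infinitely many times. So in case (i) there is no minimal direction, and Theorem~\ref{thm:dichotomy} gives the result.

In cases (ii) and (iii), suppose that the conclusion fails. Theorem~\ref{thm:equi} provides a strict surface without hyperbolic closed geodesics that satisfies the same hypothesis. This contradicts Proposition~\ref{prop:residue} in case (ii) and Proposition~\ref{prop:genus2} in case (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circle}]
In the cylinder $\R/\mathbb{Z}\times[0,1]$, identify $(x,1)$ with $(f(x),0)$. We obtain a dilation torus. Since $f$ is not a rotation, it has a break point, which gives a singularity with nontrivial dilation ratio. The first return map to the bottom circle in direction $(t,1)$ is $x\mapsto f(x+t)$. The result follows from Theorem~\ref{thm:main}.
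\end{proof}

\begin{thebibliography}{KMS}

\bibitem[Be]{Be} L. Bers, \textit{Holomorphic differentials as functions of moduli}, Bull. Amer. Math. Soc. 67 (1961), 206--210.

\bibitem[BFG]{BFG} A. Boulanger, C. Fougeron, S. Ghazouani, \textit{Cascades in the dynamics of affine interval exchange maps}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem[BGT]{BGT} A. Boulanger, S. Ghazouani, G. Tahar, \textit{Closed geodesics in dilation surfaces}, Geom. Topol. 29 (2025), 2217--2250.

\bibitem[BG]{BG} X. Buff, N. Goncharuk, \textit{Complex rotation numbers}, J. Mod. Dyn. 9 (2015).

\bibitem[DFG]{DFG} E. Duryev, C. Fougeron, S. Ghazouani, \textit{Dilation surfaces and their Veech groups}, J. Mod. Dyn. 14 (2019).

\bibitem[EM]{EM} A. Eskin, H. Masur, \textit{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems 21 (2001).

\bibitem[Fo]{Fo} G. Forni, \textit{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

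\bibitem[Gh]{Gh} S. Ghazouani, \textit{Teichm\"uller dynamics, dilation tori and piecewise affine circle homeomorphisms}, arXiv:1803.10129.

\bibitem[Gu]{Gu} F. Gu\'eritaud, \textit{Veering triangulations and Cannon-Thurston maps}, J. Topol. 9 (2016).

\bibitem[HW]{HW} M. Haberle, J. Wang, \textit{A full study of the dynamics on one-holed dilation tori}, arXiv:2012.04159.

\bibitem[KMS]{KMS} S. Kerckhoff, H. Masur, J. Smillie, \textit{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).

\bibitem[MMY]{MMY} S. Marmi, P. Moussa, J.-C. Yoccoz, \textit{Affine interval exchange maps with a wandering interval}, arXiv:0805.4737.

\bibitem[MW]{MW} Y. Minsky, B. Weiss, \textit{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. 552 (2002).

\bibitem[Ta]{Ta} G. Tahar, \textit{Horizon saddle connections and Morse-Smale dynamics of dilation surfaces}, arXiv:2107.11745.

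\end{thebibliography}

\end{document}
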